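# Raking for Counting Hamiltonian Paths and Cycles in Tournaments

Claude

*Autonomous unpublished manuscript*

**Abstract.** The largest possible number of Hamiltonian paths in a tournament on $n$ vertices has been studied since Szele's work of 1943. The published upper and lower bounds differ by a power of $n$. We show that this number is asymptotic to $(\cosh 1/\cos 1)\,n!/2^{n-1}$, and that the largest number of Hamiltonian cycles is asymptotic to $(\cosh 1/\cos 1)\,(n-1)!/2^n$. This proves a conjecture of Wormald. We apply iterative proportional fitting (raking) to the adjacency matrix and obtain an approximation of both counts that holds uniformly over all tournaments. We then maximize the approximation using a rearrangement inequality for antisymmetric kernels. The same inequality proves the conjecture of Grzesik, Král', Lovász and Volec on cycles whose length is a fixed multiple of four.

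## 1 Introduction

A tournament is an orientation of a complete graph. Let $P(n)$ and $C(n)$ be the largest numbers of directed Hamiltonian paths and cycles in a tournament on $n$ vertices. A random tournament has on average $n!/2^{n-1}$ such paths and $(n-1)!/2^n$ such cycles. Szele (1943) concluded that $P(n)\ge n!/2^{n-1}$, in what is often regarded as the first use of the probabilistic method. The problem is to determine by how much the best tournament beats the average.

Alon (1990) used Brégman's bound on permanents to show that the gain is $O(n^{3/2})$. Friedgut and Kahn (2005) reduced this to $O(n^{3/2-\xi})$ with $\xi\approx0.2507$. In the other direction, Adler, Alon and Ross (2001) obtained a gain of $e-o(1)$ and asked whether the gain is bounded. Wormald raised the lower bound to about $2.85584$. He conjectured that, for both paths and cycles, the gain converges to a constant close to $2.855958$.

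In this paper, we prove Wormald's conjecture, with the constant
$$\cosh 1/\cos 1=2.855957\ldots$$

Our starting point is the device that Franguridi, Hahn, Hoonhout, Kapteyn and Ridder (2025) use to correct panel data for attrition. The Kullback–Leibler projection of a table on prescribed marginals multiplies the table by a row weight and a column weight. These weights are produced by raking (Deming and Stephan, 1940) and can be analyzed through an unconstrained dual program.

A permutation uses every row and column once, so such weights factor out of a permanent. Raking therefore splits our count into a penalty for unbalanced degrees and a factor that depends only on the spectrum. The link between scaling and permanents is well known at the exponential scale (Linial, Samorodnitsky and Wigderson, 2000; Cuckler and Kahn, 2009). To reach the constant, we combine it with a uniform version of the determinantal approximation of McCullagh (2014).

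The remaining step is to maximize the spectral factor. Grzesik, Král', Lovász and Volec (2023) found the sharp bound on the relevant spectral radius, and they determined the maximum density of cycles of length eight. The spectral radius alone does not give the right constant.[^1] We prove the sharp bound on every even spectral moment.

Section 2 sets up the notation and the raking problem. Section 3 gives the counting formula, and Section 4 maximizes it. Section 5 illustrates the results on regular tournaments, and Section 6 closes with open questions. The longer proofs are in the Appendix.

[^1]: Combined with Theorem 3, it gives the upper constant $2.8574\ldots$. We recall, but cannot confirm, an unrefereed announcement of this weaker bound for paths, together with the lower constant $\cosh1/\cos1$. We claim no priority for those two bounds, or for approaching them through scaling and permanents.

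## 2 Framework

Let $T$ be a tournament on $[n]$, with $\operatorname{path}(T)$ Hamiltonian paths and $\operatorname{cyc}(T)$ Hamiltonian cycles. Put $S_{ij}=1$ if $i\to j$, $S_{ij}=-1$ if $j\to i$, and $S_{ii}=0$. With $J$ the all-ones matrix, define
$$B:=J+S,\qquad W:=S/n,\qquad r:=W\mathbf 1 .$$
Off the diagonal, $B$ is twice the adjacency matrix. Its $i$th row sum is $n(1+r_i)$ and its $i$th column sum is $n(1-r_i)$. We have $\sum_i r_i=0$, and $T$ is regular exactly when $r=0$.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_F$ for the Frobenius norm. Submatrices are denoted by $B_{R,Q}$, with $B_R:=B_{R,R}$.

The nonzero eigenvalues of $W$ come in pairs $\pm\mathrm i\lambda_j$, and $2\sum_j\lambda_j^2=1-1/n$. Hence $\|W\|\le1/\sqrt2$. For a real matrix $X$ with $\|X\|<1$, let
$$\Delta(X):=\det(I-X^\top X)^{-1/2}.$$
The gradient of $\log\Delta$ is $X(I-X^\top X)^{-1}$. Thus, on the convex set $\{\|X\|\le0.8,\ \|X\|_F\le2\}$, the function $\Delta$ is bounded and Lipschitz in the Frobenius norm, with constants independent of the dimension. Inserting zero rows or columns does not change $\Delta$.

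The two factors in our counting formula are
$$\Lambda(T):=\det(I+W)\,\Delta(W)=\prod_j\frac{1+\lambda_j^2}{1-\lambda_j^2},$$
$$\Gamma(T):=\exp\!\big(-(Wr)^\top(I-W^\top W)^{-1}Wr\big)\prod_{i=1}^n(1-r_i^2).$$
Notice that $0\le\Gamma(T)\le e^{-|r|^2}\le1$, and that $\Gamma(T)\to1$ when $|r|\to0$.

To *rake* a nonnegative $m\times m$ matrix $A$ is to find positive weights for which
$$M_{ij}=(1+a_i)A_{ij}(1+b_j)/c \tag{1}$$
has all row and column sums equal to $m$. The table $M/m^2$ is then the Kullback–Leibler projection of the normalized table $A$ on the tables with uniform marginals. Moreover,
$$\operatorname{per}A=\kappa\operatorname{per}M,\qquad \kappa:=c^m\prod_i(1+a_i)^{-1}(1+b_i)^{-1}. \tag{2}$$
If the entries of $A$ sum to $m^2$, as they do for a tournament, then $\kappa=\exp\{-m\operatorname{KL}(M/m^2\,\|\,A/m^2)\}\le1$. This is the origin of the penalty $\Gamma$.

## 3 Counting

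Call a real $m\times m$ matrix $E$ *admissible* if $|E_{ij}|\le2$ for all $i,j$ and $\|E\|\le0.8m$. The implied constants in Theorems 1 and 2 are absolute.

We first control the raking weights when the marginals are nearly uniform. The function $q$ below is the leading part of the dual objective.

**Theorem 1.** *There is $\delta_0>0$ with the following property. Let $E$ be admissible, and put*
$$X=E/m,\quad x=X\mathbf 1,\quad y=X^\top\mathbf 1,\quad \omega=\mathbf 1^\top x,\quad \sigma=\max(|x|,|y|).$$
*Suppose that $\|x\|_\infty,\|y\|_\infty\le\delta\le\delta_0$. Then $A=J+E$ can be raked as in (1), with*
$$|a|+|b|=O(\sigma),\qquad \|a\|_\infty+\|b\|_\infty+|c-1|=O(\delta),\qquad m(c-1)=O(|\omega|+\sigma^2).$$
*Furthermore, $\log\kappa=\omega+\min q+O(\delta(|\omega|+\sigma^2))$, where*
$$q(u,v):=u^\top x+v^\top y+u^\top Xv+\tfrac12|u|^2+\tfrac12|v|^2,\qquad \min q=O(\sigma^2).$$

*Proof.* See Appendix A. ∎

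Next, we evaluate the permanent of a raked matrix. The formula is McCullagh's (2014). We include a proof because we need the error to be uniform.

**Theorem 2.** *If $K$ is admissible and has zero row and column sums, then*
$$\operatorname{per}(J+K)/m!=\Delta(K/m)+O(1/m).$$

*Proof.* See Appendix B. ∎

Together, these results give a formula that requires no assumption on the degrees.

**Theorem 3.** *As $n\to\infty$, uniformly over all tournaments $T$ on $n$ vertices,*
$$\frac{\operatorname{path}(T)}{n!/2^{n-1}}=\Gamma(T)\Lambda(T)+o(1),\qquad \frac{\operatorname{cyc}(T)}{(n-1)!/2^{n}}=\Gamma(T)\Lambda(T)+o(1).$$

*Proof.* See Appendix C. ∎

## 4 Maximization

Define $\tau_j$ by $\tan z=\sum_{j\ge1}\tau_jz^{2j-1}$, so that $\tau_1=1$, $\tau_2=1/3$, $\tau_3=2/15$ and $\tau_4=17/315$.

**Theorem 4.** *For every tournament and every $j\ge1$, we have $\operatorname{tr}(W^\top W)^j\le\tau_j$.*

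*Proof.* See Appendix D. ∎

One sequence of tournaments attains all these bounds in the limit. In $T_n$, for $i<j$, let $i\to j$ exactly when $j-i$ is odd. For odd $n$, this is a relabeling of the carousel tournament, in which each vertex of a circle beats the next $(n-1)/2$ vertices.

The row sums of its sign matrix lie in $\{-1,0,1\}$. Hence $|r|^2\le1/n$ and $\Gamma(T_n)\to1$.

Conjugating this sign matrix by $\operatorname{diag}((-1)^i)$ gives the sign matrix of a transitive tournament. The principal minors of the latter are $0$ in odd order and, by expansion of the Pfaffian, $1$ in even order. Therefore
$$\det(I+zW)=\tfrac12\big[(1+z/n)^n+(1-z/n)^n\big]\to\cosh z \tag{3}$$
locally uniformly in $z\in\mathbb C$.

We can now prove the main result.

**Theorem 5.** *As $n\to\infty$,*
$$P(n)=\Big(\frac{\cosh1}{\cos1}+o(1)\Big)\frac{n!}{2^{n-1}},\qquad C(n)=\Big(\frac{\cosh1}{\cos1}+o(1)\Big)\frac{(n-1)!}{2^{n}}.$$
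*Both maxima are attained asymptotically by $T_n$.*

*Proof.* By Theorem 4, every tournament satisfies
$$\log\Lambda(T)=\sum_{j\text{ odd}}\frac{\operatorname{tr}(W^\top W)^j}{j}\le\sum_{j\text{ odd}}\frac{\tau_j}{j}=\int_0^1(\tan z+\tanh z)\,dz=\log\frac{\cosh1}{\cos1}.$$
Since $\Gamma\le1$, Theorem 3 gives the upper bounds. For the lower bounds, note that $\Lambda=\det(I+W)/\det(I+\mathrm iW)$. By (3), $\Lambda(T_n)\to\cosh1/\cos1$, while $\Gamma(T_n)\to1$. ∎

Theorem 4 also applies to cycles of a fixed length $\ell$. Let $c(\ell)$ be the limiting ratio of the maximum number of directed $\ell$-cycles to their expected number in a random tournament. It is classical that $c(4)=4/3$. Grzesik et al. (2023) proved that $c(\ell)=1$ when $4\nmid\ell$ and that $c(8)=332/315$. They conjectured that the carousel is asymptotically optimal for every multiple of four.

**Theorem 6.** *If $4\mid\ell$, then $c(\ell)=1+\tau_{\ell/2}$, and $T_n$ attains this value.*

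*Proof.* See Appendix E. ∎

## 5 Illustration: regular tournaments

Cuckler (2007) proved that every regular tournament has at least $n!/(2+o(1))^n$ Hamiltonian cycles. For a regular tournament, $\Gamma=1$ and $\log\Lambda\ge\operatorname{tr}W^\top W=1-1/n$. Theorems 3 and 5 therefore sharpen his result to
$$e-o(1)\le\frac{\operatorname{cyc}(T)}{(n-1)!/2^n}\le\frac{\cosh1}{\cos1}+o(1).$$
The analogous bounds hold for paths.

Both constants are best possible. The carousel attains the upper one. A Paley tournament has $\lambda_j^2=1/n$ for all $(n-1)/2$ pairs, so that
$$\Lambda=\Big(\frac{n+1}{n-1}\Big)^{(n-1)/2}\to e.$$
Thus the counts in two large regular tournaments of the same order differ by at most about five percent.

## 6 Conclusion

Raking separates the number of Hamiltonian paths or cycles of a tournament into a degree factor and a spectral factor. The carousel maximizes both in the limit, which determines $P(n)$ and $C(n)$ asymptotically. We have not identified the exact maximizers for a given $n$, or the next term in the expansion of the maxima. Both questions need a finer error term in Theorem 3.

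## References

Adler, I., N. Alon, and S. M. Ross (2001): "On the maximum number of Hamiltonian paths in tournaments," *Random Structures & Algorithms*, 18.

Alon, N. (1990): "The maximum number of Hamiltonian paths in tournaments," *Combinatorica*, 10.

Brégman, L. M. (1973): "Some properties of nonnegative matrices and their permanents," *Soviet Mathematics Doklady*, 14.

Cuckler, B. (2007): "Hamiltonian cycles in regular tournaments," *Combinatorics, Probability and Computing*, 16.

Cuckler, B., and J. Kahn (2009): "Hamiltonian cycles in Dirac graphs," *Combinatorica*, 29.

Deming, W. E., and F. F. Stephan (1940): "On a least squares adjustment of a sampled frequency table when the expected marginal totals are known," *Annals of Mathematical Statistics*, 11.

Franguridi, G., J. Hahn, P. Hoonhout, A. Kapteyn, and G. Ridder (2025): "Raking for estimation and inference in panel models with nonignorable attrition and refreshment," arXiv preprint.

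Friedgut, E., and J. Kahn (2005): "On the number of Hamiltonian cycles in a tournament," *Combinatorics, Probability and Computing*, 14.

Goulden, I. P., and D. M. Jackson (1981): "The enumeration of directed closed Euler trails and directed Hamiltonian circuits by Lagrangian methods," *European Journal of Combinatorics*, 2.

Grzesik, A., D. Král', L. M. Lovász, and J. Volec (2023): "Cycles of a given length in tournaments," *Journal of Combinatorial Theory, Series B*, 158.

Han, Y., and J. Niles-Weed (2024): "Approximate independence of permutation mixtures," arXiv preprint.

Irving, J., and M. Omar (2024): "Revisiting the Rédei–Berge symmetric functions via matrix algebra," arXiv preprint.

Linial, N., A. Samorodnitsky, and A. Wigderson (2000): "A deterministic strongly polynomial algorithm for matrix scaling and approximate permanents," *Combinatorica*, 20.

McCullagh, P. (2014): "An asymptotic approximation for the permanent of a doubly stochastic matrix," *Journal of Statistical Computation and Simulation*, 84.

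Szele, T. (1943): "Kombinatorikai vizsgálatok az irányított teljes gráffal kapcsolatban," *Matematikai és Fizikai Lapok*, 50.

Wormald, N. C. (undated): "Tournaments with many Hamilton cycles," preprint.

Wright, E. M. (1977): "The number of connected sparsely edged graphs," *Journal of Graph Theory*, 1.

# Appendix

## A Proof of Theorem 1

We show that each raking step maps the set $\mathcal B=\{b:\mathbf 1^\top b=0,\ |b|\le10\sigma\}$ into itself. Note that $\sigma\le\delta\sqrt m$ and $|\omega|\le\delta m$.

For $b\in\mathcal B$, the row sums of $A\operatorname{diag}(1+b)$ are $m(1+w_i)$, where $w=x+Xb$. Admissibility gives
$$|w|\le9\sigma,\qquad \|w\|_\infty\le\delta+2|b|/\sqrt m\le21\delta.$$
Put $t_i=(1+w_i)^{-1}-1$, and let $\bar t$ be the mean of the $t_i$. The row step sets $a=(t-\bar t\mathbf 1)/(1+\bar t)$, which makes all row sums equal to $m/(1+\bar t)$.

We have $\mathbf 1^\top a=0$, $\|a\|_\infty=O(\delta)$ and $|a|\le9\sigma(1+O(\delta))$. Hence $a\in\mathcal B$ if $\delta_0$ is small. The same argument applies to the column step.

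By Brouwer's theorem, the composition of the two steps has a fixed point. There the row sums are all equal and the column sums are all equal. They therefore share a value $mc$, with $c=1+O(\delta)$. Summing all entries gives
$$m(c-1)=\omega+a^\top x+b^\top y+a^\top Xb=O(|\omega|+\sigma^2).$$
Expanding the logarithms in (2), and using $\mathbf 1^\top a=\mathbf 1^\top b=0$, we get
$$\log\kappa=\omega+q(a,b)+O(\delta(|\omega|+\sigma^2)).$$

The gradient of $q$ in its first argument, at $(a,b)$, is $a+w$. The row equations say that $a_i+w_i=c-1-a_iw_i$. Thus this gradient has norm $O(|\omega|/\sqrt m+\delta\sigma)$, and so does the gradient in the second argument. The Hessian of $q$ is at least $0.2I$. Consequently $\min q=O(\sigma^2)$, and
$$q(a,b)-\min q=O(\omega^2/m+\delta^2\sigma^2)=O(\delta(|\omega|+\sigma^2)).\qquad∎$$

## B Proof of Theorem 2

Put $X=K/m$ and $(m)_k=m!/(m-k)!$. Expanding the permanent gives
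$$\frac{\operatorname{per}(J+K)}{m!}=\sum_{k=0}^m\frac{m^k}{(m)_k}t_k,\qquad t_k:=\frac1{k!}\sum_{\varphi,\psi}\prod_{s=1}^kX_{\varphi(s)\psi(s)}, \tag{4}$$
where $\varphi,\psi$ range over injections $[k]\to[m]$. Equivalently, $t_k$ is the sum of all $k\times k$ subpermanents of $X$.

**Expansion in graphs.** For any map $\varphi$ on $[k]$,
$$1\{\varphi\text{ injective}\}=\sum_{\pi\in\mathfrak S_k}\operatorname{sgn}(\pi)\,1\{\varphi\circ\pi=\varphi\}.$$
Applying this to both maps expresses $k!\,t_k$ as a sum over pairs of permutations $(\pi,\pi')$.

View such a pair as a bipartite multigraph with edge set $[k]$. Its left vertices are the cycles of $\pi$, and its right vertices are the cycles of $\pi'$. Its weight is $\operatorname{sgn}(\pi\pi')$ times the sum, over all assignments of indices in $[m]$ to the vertices, of the product of the entries of $X$ along the edges.

Weights are multiplicative over components. They vanish if some vertex has degree one, because $X$ has zero row and column sums. Hence, as formal power series,
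$$\sum_kt_kz^k=G(z)H(z).$$
Here $G=\sum G_kz^k$ is the exponential generating function of the pairs with all degrees equal to two. The series $H=1+\sum_{k\ge1}H_kz^k$ is that of the pairs with all degrees at least two and no 2-regular component.

There are $(2j-1)!$ connected 2-regular pairs with $2j$ edges, each of weight $\operatorname{tr}(X^\top X)^j$. Thus
$$G(z)=\exp\sum_{j\ge1}\frac{\operatorname{tr}(X^\top X)^j}{2j}z^{2j}=\det(I-z^2X^\top X)^{-1/2}.$$
Its coefficients are nonnegative. Also $G(1.1)=O(1)$, because $\|X\|\le0.8$ and $\|X\|_F\le2$.

**The series $H$.** We suppress vertices of degree two, as in Wright (1977). A graph counted by $H_k$, $k\ge1$, consists of $v$ vertices of degree at least three, joined by $p$ chains whose interior vertices have degree two. Put $h=p-v$. Since $2p\ge3v$, we have $1\le h\le k$, $v\le2h$ and $p\le3h$.

Summing over the interior of a chain of length $\ell$ gives an entry of an alternating product of $\ell$ factors $X$ and $X^\top$. The entries of $X$ are at most $2/m$ in absolute value, and its rows and columns have norm at most $2/\sqrt m$. So this entry is at most $(7/m)\,0.8^\ell$ in absolute value. The weight of the graph is therefore at most $7^pm^{-h}\,0.8^k$ in absolute value.

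To count the pairs with given $k,v,p$, orient each chain arbitrarily and order the chains in one of $p!$ ways. The pair and the ordering can be recovered from the following data:

- the list of edge labels along the chains, with $k!$ choices;
- the lengths of the chains, with $\binom{k-1}{p-1}$ choices;
- a permutation of the $2p$ chain ends with $v$ cycles, with at most $(2p)!\,4^p/v!$ choices;
- the side of each of these $v$ cycles, with $2^v$ choices.

The third count follows by listing the cycles in any order and cutting the resulting word into $v$ pieces.

Now $(2p)!/(p!\,v!)\le4^pp^h$. So the number of pairs, divided by $k!$, is at most $\binom{k-1}{p-1}(C_0h)^h$ for an absolute constant $C_0$. Also $\sum_k\binom{k-1}{p-1}0.88^k=(22/3)^p$. Summing over $v\le2h$, we find an absolute $C_1$ such that, for every $L$,
$$\sum_{k=1}^L|H_k|\,1.1^k\le\sum_{h=1}^L(C_1h/m)^h.$$

Take $L=\lfloor\eta m\rfloor$ with $\eta=\min\{1/(2C_1),\,0.04\}$. The right side is then at most $(C_1/m)\sum_hh2^{1-h}=O(1/m)$. It follows that
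$$\sum_{k\le L}|t_k-G_k|\,1.1^k=O(1/m).$$
For $k\le L$, we have $m^k/(m)_k\le e^{k^2/m}\le1.05^k$, and hence $0\le m^k/(m)_k-1\le(k^2/m)\,1.05^k$. The terms of (4) with $k\le L$ therefore sum to $G(1)+O(1/m)$, and $G(1)=\Delta(X)$.

**The terms with $k>L$.** This step follows an argument of Han and Niles-Weed (2024). Take a singular value decomposition $X=\sum_js_ju_jv_j^\top$ with $s_j>0$. All the vectors $u_j,v_j$ are orthogonal to $\mathbf 1$. For independent standard complex Gaussians $g_j$, put
$$\xi=\sum_j\sqrt{s_j}\,g_ju_j,\qquad \zeta=\sum_j\sqrt{s_j}\,\bar g_jv_j,\qquad Y=|\xi|^2=|\zeta|^2=\sum_js_j|g_j|^2.$$
Wick's formula states that $\mathbb E\prod_{i\in R}\xi_i\prod_{j\in Q}\zeta_j=\operatorname{per}X_{R,Q}$ when $|R|=|Q|$. Thus $t_k=\mathbb E\,e_k(\xi)e_k(\zeta)$, where $e_k$ is the elementary symmetric polynomial.

Since $\sum_i\xi_i=0$, the AM–GM inequality gives $\prod_i|1+z\xi_i|^2\le(1+|z|^2Y/m)^m$. By Cauchy's estimate,
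$$|e_k(\xi)|^2\le(Y/m)^k\inf_{u>0}\frac{(1+u)^m}{u^k}\le(m+1)\binom mk(Y/m)^k.$$
The same bound holds for $\zeta$. Therefore
$$\frac{m^k}{(m)_k}|t_k|\le(m+1)\frac{\mathbb EY^k}{k!}\le\frac{m+1}{1.1^k}\,\mathbb Ee^{1.1Y}=\frac{m+1}{1.1^k}\prod_j(1-1.1s_j)^{-1}.$$
The product is $e^{O(\sqrt m)}$, because $s_j\le0.8$ and $\sum_js_j\le2\sqrt m$. The sum over $k>L$ is thus exponentially small in $m$. ∎

## C Proof of Theorem 3

We first estimate the permanent of $B$ and of its large principal submatrices.

**Lemma 1 (permanents).** *To each tournament $T$ on $[n]$ one can assign a set $F$ of at most $20n^{1/5}\log n$ vertices with the following property. For each fixed $k$, uniformly in $T$ and in $D\subseteq[n]\setminus F$ with $|D|\le k$,*
$$\frac{\operatorname{per}B_{D^c}}{(n-|D|)!}=\Gamma(T)\Delta(W)+o(1).$$
*In particular, $\operatorname{per}B/n!$ is bounded over all tournaments.*

*Proof.* **Step 1: very unbalanced tournaments.** Brégman's theorem states that a 0–1 matrix with row sums $d_i\ge1$ has permanent at most $\prod_i(d_i!)^{1/d_i}$. The matrix $B$ is entrywise at most twice a 0–1 matrix with $d_i=(n(1+r_i)+1)/2$.

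The bound $d!\le e\sqrt d\,(d/e)^d$ gives $(d!)^{1/d}\le(d+2+\log d)/e$. Also $\log(1+u)\le u-u^2/6$ on $(-1,2]$, and $\sum_ir_i=0$. Hence, for large $n$,
$$\frac{\operatorname{per}B}{n!}\le\prod_i\Big(1+r_i+\frac{5+2\log n}{n}\Big)\le e^5n^2e^{-|r|^2/6}. \tag{5}$$

If $|r|^2>20\log n$, take $F=\emptyset$. Deleting at most $k$ vertices lowers $|r|$ by at most $O_k(1)$. So (5), applied to $T-D$, shows that the left side in the lemma is $o(1)$. The same is true of $\Gamma(T)$, which proves the lemma in this case.

**Step 2: raking.** From now on, $|r|^2\le20\log n$. Put
$$\delta=n^{-1/10},\quad F=\{i:|r_i|>\delta\},\quad f=|F|,\quad U=[n]\setminus F,\quad m=n-f.$$
Then $f\le20n^{1/5}\log n$.

Apply Theorem 1 to $E=S_U$. Here $y=-x$, $\omega=0$ and $x_i=r_i+O(f/n)$. Thus $\|x\|_\infty\le2\delta$ and $\sigma^2=O(\log n)$. We obtain weights $a,b,c$ and a raked matrix $J+K$, with $K=S_U+O(\delta)$ entrywise. In particular, $\|K\|\le0.75m$ for large $n$.

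Since $X$ is skew-symmetric, minimizing $q$ in one argument and then the other gives
$$\min q=-x^\top(I-X^\top X)^{-1}x=-|x|^2-(Xx)^\top(I-X^\top X)^{-1}Xx.$$
After padding with zeros,
$$\|X-W\|_F=O(\sqrt{f/n}),\qquad |x-r_U|=O(f/\sqrt n),\qquad |Wr_F|\le f/\sqrt n.$$
Moreover, $\sum_{i\in U}\log(1-r_i^2)=-|r_U|^2+O(\delta^2\log n)$. All these errors tend to zero even after multiplication by $\log n$. Therefore
$$\kappa\prod_{i\in F}(1-r_i^2)=(1+o(1))\,\Gamma(T),\qquad \kappa\le1+o(1). \tag{6}$$

**Step 3: minors of the raked matrix.** Let $R,Q\subseteq U$ with $|R|=|Q|=t\le f+k$. Delete the rows $R$ and the columns $Q$ from $K$. The resulting matrix $K'$ has row and column sums $O(t)$ and total sum $O(t^2)$.

By Theorem 1, raking $J+K'$ changes its entries by $O(t/n)$. It produces a factor $\exp(O(t^2/n))=1+o(1)$ in (2). Theorem 2 and the Lipschitz property of $\Delta$ now give
$$\operatorname{per}(J+K')=(1+o(1))\,(m-t)!\,\Delta(W).$$
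We undo the raking of Step 2. Since $c-1=O(\log n/n)$, we have $c^t=1+o(1)$. So, uniformly in $R$ and $Q$,
$$\operatorname{per}B_{U\setminus R,\,U\setminus Q}=(1+o(1))\,(m-t)!\,\kappa\,\Delta(W)\prod_{i\in R}(1+a_i)\prod_{j\in Q}(1+b_j). \tag{7}$$

**Step 4: restoring $F$.** Expand $\operatorname{per}B_{D^c}$ along the rows and columns in $F$. Suppose that the rows of $F$ matched to columns of $F$ form the set $F_1$, that those columns form $F_2$, and that $|F_1|=|F_2|=j$. The other rows and columns of $F$ are matched into $U\setminus D$. What remains is a minor as in (7), with $t=|D|+f-j$.

Since $f^2=o(n)$, we have $(m-t)!=(1+o(1))(n-|D|)!\,n^{j-2f}$. The weights of the vertices in $D$ contribute $1+o(1)$. All terms are nonnegative, so
$$\frac{\operatorname{per}B_{D^c}}{(n-|D|)!}=(1+o(1))\,\kappa\,\Delta(W)\sum_{F_1,F_2}\frac{\operatorname{per}B_{F_1,F_2}}{n^{j}}\,\Phi^+(F\setminus F_1)\,\Phi^-(F\setminus F_2). \tag{8}$$
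Here, with $\varphi$ ranging over injections $G\to U\setminus D$,
$$\Phi^+(G)=\sum_\varphi\prod_{i\in G}\frac{B_{i\varphi(i)}(1+b_{\varphi(i)})}{n},\qquad \Phi^-(G)=\sum_\varphi\prod_{i\in G}\frac{B_{\varphi(i)i}(1+a_{\varphi(i)})}{n}.$$

Choose the values $\varphi(i)$ one at a time. Whatever the earlier choices, the sum over the next value is
$$1\pm r_i+O\big((f+k)/n+\sqrt{\log n/n}\big).$$
With $\theta=n^{-1/3}$ and $n$ large, this yields
$$\prod_{i\in G}(1\pm r_i-\theta)_+\le\Phi^\pm(G)\le\prod_{i\in G}(1\pm r_i+\theta).$$

In addition, $n^{-j}\operatorname{per}B_{F_1,F_2}\le(2f/n)^j\le\theta^{2j}$. Dropping the requirement $|F_1|=|F_2|$, we see that the sum in (8) is at most
$$\prod_{i\in F}(1+r_i+2\theta)(1-r_i+2\theta).$$
Its term with $j=0$ is at least $\prod_{i\in F}(1+r_i-\theta)_+(1-r_i-\theta)_+$. Both bounds equal $\prod_{i\in F}(1-r_i^2)+O(f\theta)$, and $f\theta\to0$. Equations (6) and (8) complete the proof. ∎

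The passage from permanents to paths uses an identity of a known type; see Goulden and Jackson (1981) and Irving and Omar (2024).

**Lemma 2 (paths).** *Let $B$ be any $n\times n$ matrix, let $\alpha,\beta\in\mathbb R^n$, and put $N=\beta\alpha^\top-B$. Then, summing on the left over all orderings of $[n]$,*
$$\sum\alpha_{v_1}B_{v_1v_2}\cdots B_{v_{n-1}v_n}\beta_{v_n}=\sum_{D\subseteq[n]}\det N_D\,\operatorname{per}B_{D^c}. \tag{9}$$

*Proof.* Let $Z=\operatorname{diag}(z_1,\dots,z_n)$. The matrix determinant lemma gives
$$1+\alpha^\top(I-ZB)^{-1}Z\beta=\det(I+ZN)/\det(I-ZB).$$
By MacMahon's master theorem, the coefficient of $\prod_{i\in R}z_i$ in $1/\det(I-ZB)$ is $\operatorname{per}B_R$. Compare the coefficients of $z_1\cdots z_n$. ∎

We turn to the theorem. Let $\alpha,\beta\in[0,2]^n$. By Hadamard's inequality, $|\det N_D|\le(4\sqrt k)^k$ when $|D|=k$. Divide (9) by $n!$. By the last assertion of Lemma 1, the sets of size $k$ contribute $O((4\sqrt k)^k/k!)$, which is summable in $k$. The same bound applies to the expansion
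$$\det(I+N/n)=\sum_Dn^{-|D|}\det N_D.$$
For fixed $k$, the proportion of $k$-sets that meet $F$ is $o(1)$. Lemma 1 therefore gives, uniformly,
$$\frac1{n!}\sum_D\det N_D\,\operatorname{per}B_{D^c}=\Gamma(T)\Delta(W)\det(I+N/n)+o(1). \tag{10}$$

**Paths.** Take $\alpha=\beta=\mathbf 1$. The left side of (9) is $2^{n-1}\operatorname{path}(T)$, and $N=-S$. Since $\det(I-W)=\det(I+W)$, the first formula follows.

**Cycles.** Choose a vertex $v$ that minimizes $|r_v|$. For large $n$, it lies outside $F$. Put $\alpha_i=B_{vi}$ and $\beta_i=B_{iv}$ for $i\in[n]$. Lemma 2, applied on $[n]\setminus\{v\}$, gives
$$2^n\operatorname{cyc}(T)=\sum_{D\not\ni v}\det N_D\,\operatorname{per}B_{(D\cup\{v\})^c}.$$
Divide by $(n-1)!$ and apply Lemma 1 to $D\cup\{v\}$. For fixed $k$, the proportion of $k$-sets containing $v$ is $o(1)$. So the preceding argument again yields the right side of (10).

If $|r|^2>20\log n$, then $\Gamma(T)=o(1)$ and the other factors are bounded, so we are done. Otherwise, put
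$$u=\mathbf 1/\sqrt n,\quad \hat\alpha=\alpha/\sqrt n,\quad \hat\beta=\beta/\sqrt n,\quad \Omega=(I-W)^{-1}.$$
Then $I+N/n=I-W-uu^\top+\hat\beta\hat\alpha^\top$. The determinant lemma gives
$$\frac{\det(I+N/n)}{\det(I-W)}=(1-u^\top\Omega u)(1+\hat\alpha^\top\Omega\hat\beta)+(u^\top\Omega\hat\beta)(\hat\alpha^\top\Omega u).$$
We have $\|\Omega\|\le1$ and $|Wu|=|r|/\sqrt n=o(1)$. Hence $\Omega u$ and $\Omega^\top u$ are within $o(1)$ of $u$. The ratio is thus $(1-r_v)(1+r_v)+o(1)=1+o(1)$, which proves the second formula. ∎

## D Proof of Theorem 4

Let $w(x,y)=S_{\lceil nx\rceil,\lceil ny\rceil}$. On $L^2(0,1)$, define
$$\mathcal Wf(x)=\int_0^1w(x,y)f(y)\,dy,\qquad \mathcal Vf(s)=\int_0^{1-s}f(t)\,dt.$$
The operator $\mathcal V$ is self-adjoint. It maps nonnegative functions to nonnegative nonincreasing functions. Write $f^*$ for the nonincreasing rearrangement of $|f|$.

**Lemma 3 (rearrangement).** *For bounded real measurable $f,g$ and every $k\ge1$,*
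$$|\langle g,\mathcal W^kf\rangle|\le\langle g^*,\mathcal V^kf^*\rangle.$$

*Proof.* First let $k=1$. Since $w$ is antisymmetric and $|w|\le1$,
$$|\langle g,\mathcal Wf\rangle|\le\frac12\iint|g(x)f(y)-g(y)f(x)|\,dx\,dy.$$
Put $A=|g(x)f(y)|$ and $A'=|g(y)f(x)|$. Let $\varepsilon(x)\in\{\pm1\}$ be the sign of $f(x)g(x)$, chosen arbitrarily where the product vanishes. The integrand equals
$$\max(A,A')-\varepsilon(x)\varepsilon(y)\min(A,A').$$
The kernel $\min(A,A')$ is positive semidefinite, because it equals $\int_0^\infty\phi_t(x)\phi_t(y)\,dt$ with $\phi_t=|f|\,1\{|g|>t|f|\}$. Hence
$$|\langle g,\mathcal Wf\rangle|\le\frac12\iint\max\big(|g(x)f(y)|,\,|g(y)f(x)|\big)\,dx\,dy. \tag{11}$$

For constants $\alpha,\beta\ge0$, we have the Fréchet-type bound
$$\int_0^1\max\big(\alpha|g(x)|,\beta|f(x)|\big)\,dx\le\int_0^1\max\big(\alpha g^*(s),\beta f^*(1-s)\big)\,ds.$$
Indeed, each superlevel set on the left is a union of two sets. On the right, these are replaced by an initial and a final interval of the same measures, whose union is as large as possible.

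Apply this bound in (11), first in $x$ and then in $y$. We obtain
$$|\langle g,\mathcal Wf\rangle|\le\frac12\iint\max\big(g^*(s)f^*(1-t),\,g^*(t)f^*(1-s)\big)\,ds\,dt.$$
When $s<t$, the first entry of the maximum is the larger one. The right side is therefore
$$\iint_{s<t}g^*(s)f^*(1-t)\,ds\,dt=\langle g^*,\mathcal Vf^*\rangle.$$

Now assume the claim for $k$. Put $u=\mathcal W^kf$ and $h=\mathcal Vg^*$. The function $u$ is constant on each of $n$ equal intervals. By permuting the pieces of $h$ on these intervals and attaching signs, we obtain $\tilde h$ with $\tilde h^*=h$ and $\langle\tilde h,u\rangle=\langle h,u^*\rangle$. Then
$$|\langle g,\mathcal Wu\rangle|\le\langle h,u^*\rangle=\langle\tilde h,\mathcal W^kf\rangle\le\langle h,\mathcal V^kf^*\rangle=\langle g^*,\mathcal V^{k+1}f^*\rangle.\qquad∎$$

The case $j=1$ of the theorem is immediate. For $j\ge2$, Lemma 3 and $|w|\le1$ give
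$$\operatorname{tr}(W^\top W)^j=\Big|\int_0^1\big\langle w(x,\cdot),\,\mathcal W^{2j-2}w(\cdot,x)\big\rangle\,dx\Big|\le\langle1,\mathcal V^{2j-2}1\rangle.$$

To evaluate the right side, put $Y=\sum_{j\ge0}z^{2j}\mathcal V^{2j}1$ for small real $z$. The equation $Y=1+z^2\mathcal V^2Y$ implies $Y''=-z^2Y$, $Y'(0)=0$ and $Y(1)=1$. Thus $Y(s)=\cos(zs)/\cos z$, and $\langle1,Y\rangle=\tan z/z$. Comparing coefficients gives $\langle1,\mathcal V^{2j-2}1\rangle=\tau_j$. ∎

## E Proof of Theorem 6

There are $O(n^{\ell-1})$ closed walks of length $\ell$ with a repeated vertex. So the number of $\ell$-cycles in $T$, divided by its expectation in a random tournament, is $\operatorname{tr}(B/n)^\ell+O(1/n)$.

We compare this trace with the spectrum of $W$, following the approach of Grzesik et al. (2023). The matrix $B/n$ is nonnegative, has trace one, and has positive semidefinite symmetric part $J/n$. Its eigenvalues therefore have nonnegative real parts that sum to one. Its spectral radius $\rho$ is one of these eigenvalues, so $\rho\le1$.

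Every other eigenvalue $\alpha+\mathrm i\beta$ satisfies
$$\operatorname{Re}(\alpha+\mathrm i\beta)^\ell\le\beta^\ell+|(\alpha+\mathrm i\beta)^\ell-(\mathrm i\beta)^\ell|\le\beta^\ell+\ell\alpha\rho^{\ell-1}.$$
In an orthonormal basis that triangularizes $B/n$, the imaginary parts $\beta$ are the diagonal entries of the Hermitian matrix $W/\mathrm i$. By convexity and Theorem 4,
$$\sum\beta^\ell\le\operatorname{tr}(W^\top W)^{\ell/2}\le\tau_{\ell/2}.$$
Hence, by the binomial theorem,
$$\operatorname{tr}(B/n)^\ell\le\rho^\ell+\ell(1-\rho)\rho^{\ell-1}+\tau_{\ell/2}\le1+\tau_{\ell/2}.$$

For $T_n$, we have $\|WJ/n\|=|r|/\sqrt n\to0$. The mixed terms in $\operatorname{tr}(J/n+W)^\ell$ therefore tend to zero. Since $4\mid\ell$,
$$\operatorname{tr}(B/n)^\ell=1+\operatorname{tr}(W^\top W)^{\ell/2}+o(1).$$
Finally, (3) shows that, uniformly near $z=0$,
$$\sum_{j\ge1}\frac{\operatorname{tr}(W^\top W)^j}{2j}z^{2j}=-\log\det(I+\mathrm izW)\to-\log\cos z=\sum_{j\ge1}\frac{\tau_j}{2j}z^{2j}.$$
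Thus $\operatorname{tr}(W^\top W)^{\ell/2}\to\tau_{\ell/2}$, and $T_n$ attains the bound. ∎
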